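\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Lat}{\mathbb L}
\newcommand{\E}{\mathcal E}
\newcommand{\Lp}{\mathcal L}
\newcommand{\dep}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The Discrete Isocapacitary Problem: Exact Fluctuations and Their Limit Profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

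\begin{document}

\begin{abstract}
The subsets of $\Zd$, $d\ge3$, of least capacity among those with $N$ points approach a Euclidean ball as $N\to\infty$. We determine the leading term of their deviation from the ball. Measured in lattice units, the radial displacement of the boundary converges, at a power rate, to an explicit unbounded function $h$ on the sphere, the same for all minimizers. It follows that every minimizer differs from the closest ball of volume $N$ by $(c_d+o(1))N^{1-1/d}$ points, with an explicit $c_d>0$. We also prove that the thinnest annulus containing its boundary has width of exact order $\log^2N$, and we compute the second term in the expansion of the minimal capacity. The proof rests on an Euler--Lagrange equation obtained by translating pieces of a minimizer along long, almost tangential lattice vectors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

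The ball has the least Newtonian capacity among the subsets of $\Rd$, $d\ge3$, of given volume, and the deficit in this inequality controls the square of the distance from a ball \cite{DMM}. On a lattice the rotational symmetry is lost, and the optimal sets are not known explicitly. The basic questions are then how far they are from a ball, and in what way they differ from it.

The capacity of a finite set $X\subset\Zd$ is
\[
\capa(X)=\inf\Big\{\sum_{\{x,y\}\colon|x-y|=1}|u(x)-u(y)|^2\ \colon\ \#\operatorname{supp}u<\infty,\ u\ge1\text{ on }X\Big\}.
\]
Let $m_N$ be its least value among sets with $N$ points, call $X$ \emph{optimal} if it attains $m_N$, and define $R$ by $|B_R|=N$. Cicalese, Kreutz and Mansoor \cite{CKM}, whose capacity differs from ours by a factor depending only on $N$, proved that optimal sets satisfy
\begin{equation}\label{eq:CKM}
\min_y\#\big(X\triangle(B_R(y)\cap\Zd)\big)\le CN^{1-\frac1{2d}}.
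\end{equation}
Following \cite{CL}, they embed $X$ in $\Rd$ and apply the quantitative inequality. The embedding causes a relative error $R^{-1}$ in the energy, and the exponent in \eqref{eq:CKM} comes from its square root. The same exponent was obtained for the discrete Faber--Krahn problem in \cite{CKLM} and, up to logarithms, for eigenvalue optimizers in periodic media by Feldman \cite{F}. The latter paper leaves open both the next term of the optimal value and the true behaviour of exact minimizers. Sharp fluctuation laws are known for the edge-isoperimetric problem \cite{MPSS,MS}, where the proofs are combinatorial.

In this paper we identify the leading term of the fluctuations. Let $\Sp$ be the unit sphere, let $\psi(\xi)=\sum_{j=1}^d2(1-\cos\xi_j)$, and set
\begin{equation}\label{eq:sigma}
\sigma(\theta)=-\frac1\pi\int_0^\infty\log\frac{\psi(t\theta)}{|t\theta|^2}\,\frac{\mathrm dt}{t^2},
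\qquad
h=-\frac12\sum_{k\ge1}(k+d-3)\,\sigma_{[k]},
\end{equation}
where $\sigma_{[k]}$ is the component of $\sigma|_\Sp$ in the spherical harmonics of degree $k$. Theorem~\ref{thm:main} says that, up to $O(R^{d-1-\gamma})$ points and a regularization of $h$, every optimal set with barycentre $z$ is
\[
\Big\{x\in\Zd\colon|x-z|<R+h\Big(\frac{x-z}{|x-z|}\Big)\Big\}.
\]
Here $\gamma>0$ depends only on $d$. In place of \eqref{eq:CKM} we obtain the asymptotic equality
\[
\min_y\#\big(X\triangle(B_R(y)\cap\Zd)\big)=\big(\|h\|_{L^1(\Sp)}+o(1)\big)\Big(\frac N{|B_1|}\Big)^{1-\frac1d},\qquad 0<\|h\|_{L^1(\Sp)}<\infty .
\]
The theorem also shows that the largest distance of the boundary from the best sphere has exact order $\log^2N$, and that
\[
m_N=(d-2)|\Sp|(R-\bar\sigma)^{d-2}+O(R^{d-3-\gamma}),
\]
where $\bar\sigma$ is the mean of $\sigma$ on $\Sp$.

The integral defining $\sigma$ is Siegmund's overshoot constant \cite{S} for the walk projected on $\theta$. Such constants are known to act as boundary corrections for random walks, see \cite{MCZ,K}. Heuristically, the lattice moves a boundary with normal $\theta$ inwards by $\sigma(\theta)$, and minimizing the resulting continuum energy to second order gives $h$. This cannot be justified by a two-term expansion of the energy, because the deformation $h$ changes the energy by much less than the surface term.

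We therefore work with first variations. Translating a piece of $X$ by a unit vector gives an Euler--Lagrange equation with a logarithmic error, which yields the upper bound $\log^2N$. This error is larger than the term that determines $h$. To remove it, we approximate a small smooth vector field by a random, piecewise constant field of long lattice vectors that are almost tangent to the boundary. In dimension $d\ge3$ there are enough such vectors to make the cost of the cuts negligible. The resulting variation is a quadratic form in the potential. We compute it from the fact that $X$ is locally ordered with respect to its translates.

Several ingredients are borrowed. The passage to the continuum in Lemma~\ref{lem:rough} is that of \cite{CKLM,CKM}. The nondegeneracy argument goes back to Alt and Caffarelli \cite{AC}, Lemma~\ref{lem:tilt} is an analogue of Allard's tilt-excess inequality, and we use the monotonicity formula of Weiss \cite{W}. Comparison with translates comes from the theory of plane-like minimizers \cite{CdL}, and in quantitative form from \cite{CSV}. The random field is an instance of randomized rounding. We treat exact minimizers of the absolute capacity only, whereas \cite{CKM} also covers almost minimizers and the relative capacity.

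Section~\ref{sec:not} collects notation and two tools. Section~\ref{sec:cap} contains the basic properties of the potential and of $\sigma$. In Section~\ref{sec:main} we state the main theorem and deduce it from three propositions on the structure of optimal sets. These are proved in Sections~\ref{sec:unit} and~\ref{sec:long}.

\section{Notation and Preliminaries}\label{sec:not}

Throughout, $d\ge3$, $N$ is large and $B=B_R$. The constants $c,C>0$ depend only on $d$ and on the order of the derivative being estimated. We write $f\lessapprox g$, or $f=O^*(g)$, if $|f|\le C(\log R)^Cg$. We put $\hat x=x/|x|$, and functions on $\Sp$ are evaluated at $\hat x$ when they are integrated over $\partial B$. The letter $e$ ranges over $\pm e_1,\dots,\pm e_d$. For $n\in\Zd$ we write $f_n=f(\cdot-n)$, and for a set of lattice points $X^\square=X+[-\frac12,\frac12]^d$. For a vector field $\Phi$ we let $(\nabla\Phi)_{ij}=\partial_j\Phi^i$ and $M_\Phi=(\dv\Phi)\,\mathrm{Id}-\nabla\Phi-\nabla\Phi^T$. Rellich's identity reads
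\begin{equation}\label{eq:rellich}
2(\Phi\cdot\nabla f)\Delta f=\nabla f\cdot M_\Phi\nabla f+\dv\big(2(\Phi\cdot\nabla f)\nabla f-|\nabla f|^2\Phi\big).
\end{equation}

\subsection{Discrete Dirichlet energy}
Let $\E(f)=\sum_{\{x,y\}}(f(x)-f(y))^2$, the sum being over edges, and let $\Lp f(x)=\sum_e(f(x+e)-f(x))$. For finitely supported $\chi$,
\begin{equation}\label{eq:product}
\E(\chi f)=\sum_{\{x,y\}}f(x)f(y)(\chi(x)-\chi(y))^2-\sum\chi^2f\Lp f.
\end{equation}
A lattice function is identified with its piecewise affine interpolation on the Kuhn triangulation, for which $\int|\nabla f|^2=\E(f)$, see \cite{CKLM}. We use the maximum principle, Harnack's inequality, the interior estimates for differences of $\Lp$-harmonic functions, and the mean value inequality for nonnegative subharmonic functions. The Green function of $-\Lp$ satisfies $G(x)=|x|^{2-d}/((d-2)|\Sp|)+O(|x|^{-d})$. We refer to \cite[Chapters 4 and 6]{LL}.

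\subsection{Spherical harmonics and test fields}
Fix a smooth $\vartheta\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $K$ a power of $2$ put $\Pi_{\le K}f=\sum_k\vartheta(k/K)f_{[k]}$, and for $K\ge2$ put $\Pi_K=\Pi_{\le K}-\Pi_{\le K/2}$. Thus $\Pi_K$ involves only degrees $k\ge2$. If $b$ is smooth, supported in $[0,2]$ and constant near $0$, the kernel $Z_K$ of $f\mapsto\sum b(k/K)f_{[k]}$ satisfies
\begin{equation}\label{eq:kernel}
|\nabla^j_\theta Z_K(\theta,\theta')|\le CK^{d-1+j}(1+K|\theta-\theta'|)^{-2d},
\end{equation}
with $C$ depending also on finitely many derivatives of $b$, see \cite[Section 2.6]{DX}.

Let $K\ge2$ and $s=R/K$. Let $\eta$ be a radial cutoff at scale $s$ that vanishes on $B_{R-s/4}$ and equals $1$ outside $B_{R-s/8}$. Given a measure $\phi$ on $\Sp$, we set $Y=\Pi_K\phi$ and
\[
\Phi_{K,\phi}(x)=R\,\eta(x)\sum_k\frac{(|x|/R)^{1-k}}{2k(1-k)}\big(kY_{[k]}\,\hat x+\nabla_\Sp Y_{[k]}\big),
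\qquad
F_{K,\phi}(\theta)=\frac12\sum_k\Big(Y_{[k]}\,\theta-\frac1k\nabla_\Sp Y_{[k]}\Big).
\]

\begin{lemma}\label{lem:fields}
The field $\Phi=\Phi_{K,\phi}$ satisfies $M_\Phi\hat x=0$ for $|x|\ge R-s/8$. On $\partial B$ we have $\dv\Phi=\Pi_K\phi$ and $\nabla\Phi^T\hat x=F_{K,\phi}$, and $\int_{\partial B}\Phi\cdot\hat x=0$. If $|\phi|\le1$, then $|\nabla^j\Phi|\le Cs^{1-j}$ for all $j\ge0$. If $\phi$ is the mass $K^{1-d}$ at $\hat x_0$, where $x_0\in\partial B$, then $|\nabla^j\Phi|\le Cs^{1-j}\omega_{s,x_0}$, where
\[
\omega_{s,x_0}(x)=\big(1+\min\{|x-x_0|,R\}/s\big)^{-2d}.
\]
\end{lemma}

\begin{proof}
Where $\eta=1$, the $k$-th summand has the form $\Theta=|x|^{2-2k}\nabla P$, with $P$ a homogeneous harmonic polynomial of degree $k$. We have
\[
\dv\Theta=2k(1-k)|x|^{-2k}P,\qquad\nabla\Theta\,x=(1-k)\Theta,\qquad\nabla\Theta^Tx=\nabla(x\cdot\Theta)-\Theta=(k-1)\Theta+(\dv\Theta)x .
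\]
This gives the identities. The bounds are immediate for $K=2$. For $K\ge4$ they follow from \eqref{eq:kernel}. Indeed, on $[\frac12,2]$ each derivative of $y\mapsto(|x|/R)^{1-Ky}$ is at most $C(|x|/R)^{-K/8}$ when $|x|\ge R-s/4$.
\end{proof}

\subsection{Thin fundamental cells}\label{sec:cells}
Let $1/R\le\rho\le1$. For $\theta\in\Sp$ consider the Euclidean norm
\[
\|y\|_\theta^2=(y\cdot\theta)^2+\rho^2|y-(y\cdot\theta)\theta|^2 .
\]
Let $\mathcal C_\theta$ be the Voronoi cell of $\Zd$ for this norm, and let $\eps(\theta)=\max_{\mathcal C_\theta}\|\cdot\|_\theta$ be the covering radius. The cell is symmetric, has volume $1$ and tiles $\Rd$. Therefore
\[
c\rho^{1-1/d}\le\eps(\theta)\le C,\qquad\mathcal C_\theta\subset\{|y\cdot\theta|\le\eps(\theta),\ |y|\le C/\rho\}.
\]
If $|\theta-\theta'|\le C\rho$, the two norms are comparable, and so are $\eps(\theta)$ and $\eps(\theta')$. For a constant $C_0=C_0(d)$, which we may enlarge from one occurrence to the next, put
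\[
\mathcal R(\theta)=\sum_{m\in\Zd,\ 0<|m|\le R}|m|^{1-d}\,\one\{|m\cdot\theta|\le C_0\eps(\theta)\}.
\]

\begin{lemma}\label{lem:dioph}
We have $\int_\Sp(\eps^2+\eps\mathcal R)\lessapprox\rho^{2-2/d}$.
\end{lemma}

\begin{proof}
The covering radius of a lattice times the length of a shortest nonzero dual vector is at most $d/2$, see \cite{Ba}. So if $\eps(\theta)\in[t,2t]$, there is $k\in\Zd\setminus\{0\}$ with $|k|\le C/t$ and $|k-(k\cdot\theta)\theta|\le C\rho/t$. Then $\theta$ lies within $C\rho/(t|k|)$ of $\pm\hat k$. These caps have total measure at most $C\rho^{d-1}t^{-d}$. Summing over dyadic $t\ge c\rho^{1-1/d}$ gives the bound for $\eps^2$.

Next, for each $j\in\mathbb Z$ there are at most $C(L_1L_2)^{d-1}$ pairs of nonzero lattice vectors with $|m|\le L_1$, $|k|\le L_2$ and $m\cdot k=j$. To see this, assume $L_1\le L_2$ and fix $m$, say with $|m_d|=|m|_\infty$. Then $k$ is determined by $(k_1,\dots,k_{d-1})$, which satisfies a congruence modulo $m_d$ of density at most $\gcd(m)/|m_d|$. Since $d\ge3$, we have $\sum_{|m|\le L_1}\gcd(m)/|m|\le CL_1^{d-1}$, and the claim follows.

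Now fix dyadic sizes $t,L_1,L_2$ of $\eps(\theta),|m|,|k|$, where $|m\cdot\theta|\le Ct$ and $k$ is as above. Then $|m\cdot k|\le C(1+L_1\rho/t)$. For given $(m,k)$, the direction $\theta$ lies in caps of radius $\varrho=C\rho/(tL_2)$ and in a band of width $Ct/L_1$. As $L_2\le C/t$, this set has measure at most $C\varrho^{d-1}\min\{1,t/(L_1\rho)\}$. The contribution to $\int\eps\mathcal R$ is thus at most
\[
Ct\,L_1^{1-d}(L_1L_2)^{d-1}\varrho^{d-1}\le C\rho^{d-1}t^{2-d}\le C\rho^{2-2/d}.
\]
There are $O(\log^3R)$ choices of the sizes.
\end{proof}

\section{Discrete capacity}\label{sec:cap}

Optimal sets exist. Indeed, along a subsequence a minimizing sequence consists of translates of fixed sets $Y_i$ whose mutual distances diverge. Its capacity tends to $\sum\capa(Y_i)$, and by subadditivity any disjoint union of translates of the $Y_i$ is optimal.

From now on $X$ is an optimal set with $N$ points, and $\partial X$ is the set of its points having a neighbour outside $X$. Let $u$ be its capacitary potential, which equals $1$ on $X$, is harmonic elsewhere and tends to $0$ at infinity. We normalize it by setting
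\[
A=\frac R{d-2},\qquad v=A(1-u),\qquad\mu=\Lp v .
\]
Then $\mu\ge0$ is supported on $\partial X$, $v\mu=0$, $v=A-G*\mu$, and $\E(v)=A\sum\mu=A^2m_N$. The corresponding function for the ball $B$ is the positive part $V_+$ of $V(x)=A(1-(R/|x|)^{d-2})$. Note that $|\nabla V|=1$ on $\partial B$. We put $\delta(x)=1+\operatorname{dist}(x,\partial X)$.

\subsection{Properties of the potential of an optimal set}

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item $|\nabla v|\le C$, $v\ge c$ at lattice points outside $X$, $c\le\mu\le C$ on $\partial X$, and $\#\partial X\le CR^{d-1}$.
\item $\max_{B_t(y)}v\ge ct$ for lattice points $y\notin X$ and $t\le cR$.
\item For every $x$ and $1\le s\le10R$, $\#(\partial X\cap B_s(x))\le Cs^{d-1}$ and $\sum_{B_s(x)}1/\delta\le Cs^{d-1}\log R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the asymptotics of $G$, a lattice ball of radius $t$ has capacity $(d-2)|\Sp|t^{d-2}(1+O(1/t))$. Hence $m_N\le CR^{d-2}$ and $\sum\mu\le CR^{d-1}$. Changing $v$ at a single point $y\notin X$ or $x\in X$ gives
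\begin{equation}\label{eq:onepoint}
A^2(m_{N+1}-m_N)\le2d\,v(y)^2,\qquad A^2(m_N-m_{N-1})\ge\mu(x)^2/(2d).
\end{equation}
At least $cR^{d-1}$ edges leave $X$, and the values of $v$ at their outer ends add up to $\sum\mu$. So $v(y)\le C$ for some $y\notin X$. By the maximum principle for differences, $|\nabla v|\le C\max\mu$. Thus $u\ge\frac12$ on a ball of radius $cR/\max\mu$, and $m_N\le CR^{d-2}$ forces $\max\mu\ge c$. Since this applies to every large $N$, we obtain
\begin{equation}\label{eq:incr}
c\le A^2(m_{N'+1}-m_{N'})\le C\qquad\text{for }N/2\le N'\le2N .
\end{equation}
Inserting \eqref{eq:incr} in \eqref{eq:onepoint} gives $v\ge c$ outside $X$ and $\mu\le C$. The rest of (1) follows.

(2) Let $\alpha(t)=t^{-1}\max_{B_t(y)}v$, and let $16\le t\le cR$. Take a cutoff $\chi$ supported in $B_{3t/4}(y)$ and equal to $1$ on $B_{t/2}(y)$. By \eqref{eq:incr} and \eqref{eq:product},
\[
c\,\#(B_{t/2}(y)\setminus X)\le\E(v-\chi v)-\E(v)=\E(\chi v)\le C\alpha(t)^2t^d .
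\]
The mean value inequality gives $\alpha(t/4)\le C\alpha(t)^3$. If $\alpha(t)$ were small, it would stay small down to a bounded radius, contradicting $v(y)\ge c$.

(3) Summation by parts gives $\mu(B_t(x))\le Ct^{d-1}$. For $x\in\partial X$ and $C\le t\le cR$, the harmonic replacement of $v$ in $B_t(x)$ is at least $ct$ at $x$, by (2) and Harnack's inequality. Hence $\sum_{B_t(x)}G(x-\cdot)\mu\ge ct$. The ball $B_{c't}(x)$ contributes at most $Cc't+C$, so $\mu(B_t(x))\ge ct^{d-1}$. By a covering argument, at most $Cts^{d-1}$ points of $B_s(x)$ have $\delta\le t$. Now sum over dyadic $t$.
\end{proof}

We move the origin to the barycentre $z$ of $X$, so that $X$ becomes a subset of $\Lat=\Zd-z$. We put
\[
\dep(x)=1+\big||x|-R\big|,\qquad H=\max_{\partial X}\dep,\qquad\varpi(x)=\min\{1,(R/|x|)^{d-2}\},
\]
and we define the radial displacement of $X$ by
\[
h_X(\theta)=\int_0^\infty(\one_{X^\square}-\one_B)(t\theta)\dd t .
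\]

\begin{lemma}\label{lem:rough}
We have $(d-2)\E(v)=dN+O(R^{d-1})$. Uniformly over optimal sets, $H=o(R)$ and $B_{R-H}\cap\Lat\subset X\subset B_{R+H}$. Moreover $|h_X|\le CH$ and $|\Pi_{\le1}h_X|\le CH^2/R$. The lattice differences $D^j$ of any order $j\ge0$ satisfy
\begin{equation}\label{eq:close}
|v-V_+|\le CH\varpi\ \text{ everywhere},\qquad|D^j(v-V_+)|\le CH\varpi\,\dep^{-j}\ \text{ where }\dep\ge CH .
\end{equation}
\end{lemma}

\begin{proof}
Comparison with a lattice ball gives the upper bound on $\E(v)$. The interpolated function $v$ vanishes on a set of measure $N-O(R^{d-1})$, so the isocapacitary inequality gives the lower bound. By the stability theorem of \cite{DMM}, this zero set differs in measure by $o(N)$ from a ball $B_R(z')$.

The functions $u(z'+R\,\cdot)$ are uniformly Lipschitz. Any limit equals $1$ on $B_1$ and has energy at most the capacity of $B_1$, so it is the potential of $B_1$. The gradients therefore converge strongly in $L^2$. By Sobolev's inequality and the Lipschitz bound, the convergence is uniform on $\Rd$. With Lemma~\ref{lem:basic}(2), this places $X$ between the lattice balls with centre $z'$ and radii $(1\pm o(1))R$. Hence $|z'|=o(R)$ and $H=o(R)$, and the inclusions follow.

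The bound on $\Pi_{\le1}h_X$ holds because $X^\square$ and $B$ have the same volume and barycentre. The first bound in \eqref{eq:close} follows by comparing $A-v$ with multiples of $G$. The second follows from interior estimates, since $D^j\Lp V=O(R^{d-1}|x|^{-d-2-j})$.
\end{proof}

\subsection{The surface tension and the profile}\label{sec:sigma}
Since $4\sin^2(\xi_j/2)\le\psi(\xi)\le|\xi|^2$, the function $\sigma$ is positive, even and continuous on $\Sp$. A priori $h$ is an even distribution with mean zero.

For $r\ge1$ let $\kappa$ be the radial Schwartz function with Fourier transform $\vartheta(r|\xi|)$, and let $\vartheta_r(\xi)=\sum_{k\in\Zd}\vartheta(r|\xi-2\pi k|)$. For $i=1,2$ let $\Gamma_i$ be the even function on $\Zd$ with Fourier series $(1-\vartheta_r^i)/\psi$. Set
\begin{equation}\label{eq:Xi}
\beta=\frac1\pi\int_0^\infty\frac{1-\vartheta(rt)^2}{t^2}\dd t,\quad
\mathbf b(m)=\sum_ee\,\Gamma_2(m-e),\quad
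\Xi_r(\theta)=2\beta\theta-\frac12\sum_m\mathbf b(m)\sgn(m\cdot\theta).
\end{equation}
The kernel $\mathbf b$ is odd, and $\sum_m\mathbf b(m)\sin(m\cdot\xi)=(1-\vartheta_r^2)\nabla\log\psi(\xi)$. A dyadic decomposition of the Fourier series shows that $|\mathbf b(m)|\le C|m|^{1-d}$ and $|\Gamma_i(m)|\le C(1+|m|)^{2-d}$, with additional decay faster than any power of $|m|/r$.

For a smooth field $F\colon\Sp\to\Rd$ with tangential part $F^\top$, put $\langle\nabla\sigma,F\rangle=\int_\Sp\sigma\,(F\cdot\theta-\dv_\Sp F^\top)$. Since $\Delta_\Sp=-k(k+d-2)$ in degree $k$,
\begin{equation}\label{eq:hweak}
\langle\nabla\sigma,F_{K,\phi}\rangle=\int_\Sp\phi\,\Pi_Kh .
\end{equation}

\begin{lemma}\label{lem:Xi}
If $|F|\le1$, then $\big|\langle\nabla\sigma,F\rangle-\int_\Sp\Xi_r\cdot F\big|\le Cr^{-1}\log(2+\Lip F)$. Moreover $h\in L^1(\Sp)$ and $\|h-\Pi_{\le K}h\|_{L^1}\le CK^{-1/3}$.
\end{lemma}

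\begin{proof}
Let $f(\xi)=\log(\psi(\xi)/|\xi|^2)$, and let $\sigma_T$ be the integral in \eqref{eq:sigma} truncated at $t=T$. The field $W_T(\theta)=-\frac1\pi\int_0^T\nabla f(t\theta)\dd t/t$ has tangential part $\nabla_\Sp\sigma_T$ and normal part $\sigma_T-f(T\theta)/(\pi T)$. As $\int_\Sp|f(T\theta)|\le C\log T$, we get $\int W_T\cdot F\to\langle\nabla\sigma,F\rangle$. Also $\frac2\pi\int_0^T\sin(ty)\dd t/t\to\sgn y$ boundedly. So the difference to be estimated is
\[
-\frac1\pi\lim_{T\to\infty}\int_{B_T}\Big(\vartheta(r|\xi|)^2\nabla f+\sum_{k\ne0}\vartheta(r|\xi-2\pi k|)^2\nabla\log\psi\Big)\cdot\frac{F(\hat\xi)}{|\xi|^d}\dd\xi .
\]
The first term is $O(1/r)$, because $|\nabla f|\le C|\xi|$ on $B_2$. Since $\nabla\log\psi$ is odd about $2\pi k$, the $k$-th term is at most $Cr^{1-d}|k|^{-d}\min\{1,(1+\Lip F)/|k|\}$. The terms cut by $\partial B_T$ total $O(1/T)$. This proves the first claim.

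By \eqref{eq:Xi}, $\Xi_r$ has $BV$ norm at most $Cr$. If $|\phi|\le1$, then \eqref{eq:kernel} shows that $\sum Y_{[k]}/k=O(1/K)$ and that $Y$ is the divergence of a field of size $O(1/K)$. An integration by parts gives $|\int\Xi_r\cdot F_{K,\phi}|\le Cr/K$. With $r=\sqrt K$ and \eqref{eq:hweak} we find $\|\Pi_Kh\|_{L^1}\le CK^{-1/2}\log K$.
\end{proof}

\begin{lemma}\label{lem:cusp}
Let $\mathcal Ph$ be the Poisson integral of $h$. For small $t>0$,
\[
\max\{|\mathcal Ph(se_1)|\colon1-t\le s\le1-t^2\}\ge c\log^2(1/t).
\]
In particular $h$ is unbounded.
\end{lemma}

\begin{proof}
Formula \eqref{eq:sigma} extends $\sigma$ homogeneously with degree one. For small $y\in\mathbb R^{d-1}$,
\[
\sigma(e_1)-\sigma(1,y)=\frac1\pi\int_0^\infty\Big[\log\Big(1+\frac{\psi(0,sy)}{4\sin^2(s/2)}\Big)-\log(1+|y|^2)\Big]\frac{\mathrm ds}{s^2}.
\]
The range $s\le\pi$ contributes $O(|y|^2)$, and so does the second logarithm on $s\ge\pi$. If $|s-2\pi j|\le\pi$ and $1\le j\le c/|y|$, then $\psi(0,sy)\asymp j^2|y|^2$. The integral of the first logarithm over this period is then comparable to $j|y|$. For larger $j$ it is bounded. Hence $\sigma(e_1)-\sigma(\theta)\asymp|\theta-e_1|\log(1/|\theta-e_1|)$ for $\theta\in\Sp$ near $e_1$.

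The Poisson kernel at $(1-t)e_1$ is comparable to $t(t+|\theta-e_1|)^{-d}$. So $U(s)=\mathcal P\sigma(se_1)$ satisfies $U(1)-U(1-t)\asymp t\log^2(1/t)$, whence $U(1-t^2)-U(1-t)\ge ct\log^2(1/t)$. Finally, $-2\mathcal Ph(se_1)=sU'(s)+(d-3)(U(s)-\bar\sigma)$.
\end{proof}

\section{Fluctuation estimates}\label{sec:main}

For $g\colon\Sp\to\mathbb R$ let $\Omega_g=\{t\theta\colon\theta\in\Sp,\ 0\le t<R+g(\theta)\}$. We state the main result in the original coordinates.

\begin{theorem}\label{thm:main}
Let $d\ge3$, and let $\sigma$ and $h$ be given by \eqref{eq:sigma}. Then $0<\|h\|_{L^1(\Sp)}<\infty$. There are $\gamma,c,C,N_0>0$, depending only on $d$, such that the following hold for every optimal set $X\subset\Zd$ with $N\ge N_0$ points and barycentre $z$.
\begin{itemize}
\item[(i)] Limit profile: for every $g$ with $\|g\|_\infty+\Lip g\le R^{1/4}$,
\[
\Big|R^{1-d}\,\#\big(X\triangle((z+\Omega_g)\cap\Zd)\big)-\|h-g\|_{L^1(\Sp)}\Big|\le CR^{-\gamma}.
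\]
\item[(ii)] Distance from a ball:
\[
\min_{y\in\Rd}\#\big(X\triangle(B_R(y)\cap\Zd)\big)=\|h\|_{L^1(\Sp)}R^{d-1}+O(R^{d-1-\gamma}).
\]
\item[(iii)] Width of the boundary:
\[
c\log^2N\le\inf\{r_2-r_1\colon B_{r_1}(y)\cap\Zd\subset X\subset B_{r_2}(y),\ y\in\Rd\}\le C\log^2N .
\]
\item[(iv)] Minimal capacity: $m_N=(d-2)|\Sp|(R-\bar\sigma)^{d-2}+O(R^{d-3-\gamma})$.
\end{itemize}
\end{theorem}

\begin{remark}
Taking $g=\Pi_{\le K}h$ with $K\asymp R^{1/(5d)}$ in (i) determines $X$ from its barycentre, up to $O(R^{d-1-\gamma})$ points. Taking $g=0$ shows that two optimal sets differ, after a lattice translation, by $O(N^{1-1/d})$ points. We do not determine $z$ modulo $\Zd$, and we do not optimize $\gamma$.
\end{remark}

We return to the coordinates centred at $z$. The first ingredient is proved in Section~\ref{sec:unit}.

\begin{proposition}\label{prop:width}
We have $H\le C\log^2R$.
\end{proposition}

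The other two ingredients are proved in Section~\ref{sec:long}. For a large $q=q(d)$ we fix the scales
\begin{equation}\label{eq:scales}
\Lambda_0=R^{1/(200d)},\qquad r=\Lambda_0^{1/q},\qquad\rho=r^{-1/q},\qquad a=\rho^{1/6},\qquad R^{-\gamma}=\rho^{1/7}.
\end{equation}
We use these values of $\rho$ and $r$ in Sections~\ref{sec:cells} and~\ref{sec:sigma}. The exponents $C$ below do not depend on $q$, so we can choose $q$ such that every error of the form $\rho^{-C}/r$ is at most $\rho$, and every error of the form $r^C/\Lambda_0$ is at most $1/r$.

An \emph{inversion} is a pair $x\in X$, $y\in\Lat\setminus X$ with $(y-x)\cdot x\le0$. A point of $\Lat$ is \emph{bad} if the ball of radius $\Lambda_0^3$ about it contains an inversion, and \emph{good} otherwise.

\begin{proposition}\label{prop:order}
There are at most $CR^{d-1-1/20}$ bad points.
\end{proposition}

For $x\in\Rd$ put $\bar v(x)=\sum_{y\in\Lat}\kappa(x-y)v(y)$ and $\tau(x)=r+\dep(x)$. The function $\bar V=\kappa*V_+$ is radial. For all $j\ge0$ we have
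\begin{equation}\label{eq:moll}
|\nabla^j(\bar v-\bar V)|\lessapprox\varpi\,\tau^{-j},\qquad|\nabla^j\bar v|\le C\tau^{1-j},\qquad\Delta\bar v=\kappa*\mu+O(\tau^{-3}).
\end{equation}
Indeed, by Poisson's formula both convolutions with $\kappa$ reproduce polynomials. If $\dep(x)\le r$, the first bound follows from $|v-V_+|\lessapprox1$ and a Riemann sum estimate for the Lipschitz function $V_+-V_+(x)$. If $\dep(x)>r$, subtract Taylor polynomials at $x$, and use \eqref{eq:close} in $B_{\dep(x)/2}(x)$ and the decay of $\kappa$ outside. The second bound follows from the first, and the third from $\Lp\bar v=\kappa*\mu$. On $B_{R-r^2}$ the function $\bar v$ and its derivatives are smaller than any power of $1/R$.

\begin{proposition}[Euler--Lagrange equation]\label{prop:EL}
Let $\Lambda_0\le\Lambda\le R/4$. Let $\Phi$ be a smooth field supported in $\{||x|-R|\le\Lambda\}$, with $|\nabla^j\Phi|\le C\Lambda^{1-j}$ for all $j\ge0$ and $\int_{\partial B}\Phi\cdot\hat x=0$. Then
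\begin{equation}\label{eq:EL}
2\int(\Phi\cdot\nabla\bar v)\Delta\bar v+\int_{\partial B}\big(\beta\,\hat x\cdot M_\Phi\hat x+\Xi_r\cdot\nabla\Phi^T\hat x\big)-\int_{X^\square}\dv\Phi=O^*(aR^{d-1}).
\end{equation}
Moreover, if $|\nabla^j\zeta|\le C\Lambda_0^{-j}$ for $0\le j\le2$, then
\begin{equation}\label{eq:outer}
\int_{B_{2R}}\zeta\,\bar v\Delta\bar v=\beta\int_{\partial B}\zeta+O^*(R^{d-1}/r).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:Xi} and~\ref{lem:cusp} give $0<\|h\|_{L^1}<\infty$.

\noindent{\bf Step 1:} {\it Convergence of local averages.}
Let $K_0$ be the largest power of $2$ with $R/(4K_0)\ge\Lambda_0$. Let $2\le K\le K_0$, $|\phi|\le1$, $\Lambda=R/(4K)$ and $\Phi=\Phi_{K,\phi}$. We apply \eqref{eq:EL} to $\Phi$, cut off between the radii $R+\Lambda/2$ and $R+\Lambda$. By \eqref{eq:moll}, removing this cutoff changes the first integral by $O^*(R^{d-1}/\Lambda)$. By \eqref{eq:rellich}, that integral then equals $\int\nabla\bar v\cdot M_\Phi\nabla\bar v$. Since $M_\Phi\hat x=0$ outside $B_{R-r^2}$ and $\bar V$ is radial, it is at most
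\[
C\int|\nabla(\bar v-\bar V)|^2+1\lessapprox R^{d-1}/r .
\]
The term containing $\beta$ vanishes. By Lemma~\ref{lem:Xi} and \eqref{eq:hweak}, the term containing $\Xi_r$ is $R^{d-1}(\int\phi\,\Pi_Kh+O^*(1/r))$. Since $\int_B\dv\Phi=0$, the last integral in \eqref{eq:EL} is $R^{d-1}(\int\phi\,\Pi_Kh_X+O^*(1/\Lambda))$. Hence $\|\Pi_K(h_X-h)\|_{L^1}\lessapprox a$. Summing over $K$ and using Lemma~\ref{lem:rough} for the degrees $0$ and $1$, we get $\|\Pi_{\le K_0}(h_X-h)\|_{L^1}\lessapprox a$.

Let $s=\Lambda_0^2$. Let $T$ be the convolution on $\Sp$ with a smooth nonnegative zonal bump $\varphi$ of mass $1$ and radius $s/R$, and put $g_X=Th_X$. By \eqref{eq:kernel}, the operator $T(\mathrm{Id}-\Pi_{\le K_0})$ has norm $O(1/\Lambda_0)$ on $L^1$. Also $\|Th-h\|_{L^1}\le C(K^{-1/3}+Ks/R)$, where we may take $K\asymp\sqrt R$. Thus
\begin{equation}\label{eq:gX}
\|g_X-h\|_{L^1}\lessapprox a,\qquad|g_X|\le\|h_X\|_\infty\lessapprox1,\qquad\Lip g_X\lessapprox R/s .
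\end{equation}

\noindent{\bf Step 2:} {\it Proof of} (i).
We claim that good points $x$ satisfy
\begin{equation}\label{eq:graph}
|x|-R\le g_X(\hat x)+C\eps(\hat x)\ \text{ if }x\in X,\qquad|x|-R\ge g_X(\hat x)-C\eps(\hat x)\ \text{ if }x\notin X .
\end{equation}
We may assume $\dep(x)\le CH$. Write $g_X(\hat x)=\int(\one_{X^\square}-\one_B)\zeta$, where $\zeta(y)$ is $\varphi(\hat x,\hat y)|y|^{1-d}$ times a radial cutoff at scale $s$. Then $\zeta\ge0$ is supported in $B_{Cs}(x)$, and $|\nabla^2\zeta|\le Cs^{-1-d}$. The unit cube and $\mathcal C_{\hat x}$ are both symmetric, so replacing $X^\square$ by $X+\mathcal C_{\hat x}$ changes the integral by $O(\rho^{-2}/s)$. If $x\in X$, then on the support of $\zeta$ the set $X+\mathcal C_{\hat x}$ contains $\{(y-x)\cdot\hat x<-\eps(\hat x)\}$, because $x$ is good. If $x\notin X$, it is contained there in $\{(y-x)\cdot\hat x\le\eps(\hat x)\}$. As $s^2/R\le\rho$, this gives \eqref{eq:graph}.

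To count lattice points, take a partition of unity $(\zeta_i)$ on $\Sp$ at scale $\rho$, with centres $\theta_i$. Let $g_1\le g_2$ be bounded by $R^{1/4}$, with Lipschitz constants at most $\rho^2R$. Suppose $\zeta_i(\hat x)\ne0$ and $\dep(x)\le2R^{1/4}$. Then a displacement in $\mathcal C_{\theta_i}$ changes $|x|-g_j(\hat x)$ by $O(\eps(\theta_i))$ and changes $\zeta_i(\hat x)$ by $O(\rho^{-2}/R)$. Tiling by these cells gives
\[
\sum_{x\in\Lat\cap\Omega_{g_2}\setminus\Omega_{g_1}}\zeta_i(\hat x)=R^{d-1}\Big(\int_\Sp\zeta_i(g_2-g_1)+O\big(\eps(\theta_i)\rho^{d-1}\big)\Big).
\]
By Lemma~\ref{lem:dioph}, the errors add up to $O^*(\rho^{1-1/d}R^{d-1})$. First take $g_{1,2}=g_X\mp C\eps(\theta_i)$. With \eqref{eq:graph} and Proposition~\ref{prop:order}, this gives $\#(X\triangle(\Omega_{g_X}\cap\Lat))\lessapprox aR^{d-1}$. Then take $g_1=\min\{g,g_X\}$ and $g_2=\max\{g,g_X\}$. Together with \eqref{eq:gX}, this proves (i).

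\noindent{\bf Step 3:} {\it Proof of} (ii) {\it and} (iii).
If $|y|\le R^{1/5}$, then $B_R(y)=\Omega_g$ for an admissible $g$ with $g(\theta)=y\cdot\theta+O(R^{-3/5})$. Since $h$ is even, $\int|h-y\cdot\theta|\ge\int|h|$, with equality for $y=0$. If $|y|>R^{1/5}$, the symmetric difference has at least $cR^{d-1+1/5}$ points. This proves (ii).

The upper bound in (iii) is Proposition~\ref{prop:width}. For the lower bound, suppose $B_{r_1}(y)\cap\Lat\subset X\subset B_{r_2}(y)$ and $W=1+|r_2-r_1|\le\log^2R$. Comparing volumes and barycentres gives $|r_i-R|+|y|\le CW$. Hence $|g_X|\le\|h_X\|_\infty\le CW$. By \eqref{eq:gX},
\[
|\mathcal Ph(se_1)|\le CW+C(1-s)^{1-d}R^{-\gamma}\qquad\text{for }0<s<1 .
\]
Lemma~\ref{lem:cusp} with $t=R^{-\gamma/(2d)}$ yields $W\ge c\log^2R$. Since always $r_2-r_1\ge-C$, (iii) follows.

\noindent{\bf Step 4:} {\it Proof of} (iv).
Let $\Phi=\phi(|x|)\hat x$ with $\phi(t)=A((t/R)^{d-1}-t/R)$. Then $\phi(R)=0$, $\phi'(R)=1$, $M_\Phi\hat x=-\hat x$ and $\Phi\cdot\nabla V=V$. Apply \eqref{eq:EL} to $\Phi$ cut off at $\Lambda=R/4$. The last integral is $O^*(R^{d-2})$, because $|X^\square|=|B|$. The second is $(\bar\sigma-\beta+O(1/r))|\partial B|$. In the first we may remove the cutoff and integrate over $B_{2R}$. The tangential gradient of $\bar v$ is that of $\bar v-\bar V$. So by \eqref{eq:rellich} and \eqref{eq:outer}, up to errors $O^*(R^{d-1}/r)$, the first term equals
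\[
\int_{\partial B_{2R}}\phi\,(\partial_{\hat x}\bar v)^2-\int_{B_{2R}}|\nabla\bar v|^2=\int_{\partial B_{2R}}\partial_{\hat x}\bar v\,(\phi\,\partial_{\hat x}\bar v-\bar v)+\beta|\partial B| .
\]
On $\partial B_{2R}$ we have $\partial_{\hat x}\bar v=2^{1-d}+O^*(1/R)$ and $\phi\,\partial_{\hat x}\bar v-\bar v=O^*(1)$. On $B_{3R}\setminus B_{3R/2}$, the function $A-\bar v$ differs from the Newtonian potential of $\mu$ by $O(1/R)$. The difference has Laplacian $O(R^{-3})$, hence gradient $O(R^{-2})$ on $\partial B_{2R}$. By Newton's theorem on spherical means, the last boundary integral is $A(\sum\mu-|\partial B|)+O^*(R^{d-2})$. Altogether,
\[
A\Big(\sum\mu-|\partial B|\Big)=-\bar\sigma|\partial B|+O^*(aR^{d-1}).
\]
Since $m_N=\sum\mu/A$, this is (iv).
\end{proof}

\section{Unit translations and the width of optimal sets}\label{sec:unit}

In this section we prove Proposition~\ref{prop:width}, using only Sections~\ref{sec:not} and~\ref{sec:cap}.

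\subsection{An approximate Euler--Lagrange equation}
Put
\[
J_e=v\mu_e-v_e\mu,\qquad I_e=\one_{X+e}-\one_X,\qquad\Per(D)=\sum_{x\in D,\ y\notin D,\ |x-y|=1}\frac1{\delta(x)} .
\]
Replacing $(D,e)$ by $(D-e,-e)$ changes the signs of $\sum_DJ_e$ and $\sum_DI_e$.

\begin{lemma}\label{lem:cut}
For every finite $D\subset\Lat$ there is a function $v'$ that vanishes on $(X\setminus D)\cup((X+e)\cap D)$, a set of $N+\sum_DI_e$ points, and satisfies
\[
\E(v')\le\E(v)+\sum_DJ_e+C\Per(D).
\]
It equals $v$ at distance greater than $C+\frac19\max_D\delta$ from $D$.
\end{lemma}

\begin{proof}
Let $\chi(x)$ be the mean of $\one_{D^\square}$ over $B_{\delta(x)/10}(x)$. Then $\chi=\one_D$ on $X\triangle(X+e)$, so $v'=v-\chi(v-v_e)$ vanishes on the required set. The products $v\mu_e$ and $v_e\mu$ are supported in $X\triangle(X+e)$, and $|v-v_e|\le C$. By \eqref{eq:product},
\[
\E(v')-\E(v)\le-2\sum\chi v_e\mu+\sum\chi^2(v\mu_e+v_e\mu)+C\E(\chi)=\sum_DJ_e+C\E(\chi).
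\]
A difference of $\chi$ at $x$ is at most $C/\delta(x)$. It is also at most $C\delta(x)^{-d}$ times the number of boundary edges of $D$ in $B_{\delta(x)/5+C}(x)$. Multiplying these two bounds and summing over $x$ gives $\E(\chi)\le C\Per(D)$.
\end{proof}

\begin{proposition}\label{prop:crude}
\begin{enumerate}
\item For $|k|\le N/2$,
\[
|A^2(m_{N+k}-m_N)-k|\le C\big(|k|^{\frac{d-2}{d-1}}+k^2R^{-d}\big)\log R .
\]
\item Let $x_0\in\partial B$ and $H\le s\le R$. Suppose $|\nabla^j\Phi|\le s^{1-j}\omega_{s,x_0}$ on $\Rd$ for $j=1,2$, and on $B_{2R}$ for $j=0$. Suppose $\zeta$ is supported in $B_s(x_0)$ and $|\nabla^j\zeta|\le s^{-j}$ for $0\le j\le2$. Then
\[
\Big|\int\nabla v\cdot M_\Phi\nabla v-\int_{X^\square}\dv\Phi\Big|+\Big|\int\nabla v\cdot\nabla(\zeta v)\Big|\le Cs^{d-1}\log R .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1:} {\it A Lagrange multiplier.}
Let $Q\subset\mathbb Z^{d-1}$ be a cube about the origin of side $\lfloor cR\rfloor$, with $c$ small, and let $1\le k\le\#Q$. Choose $k$ points of $Q$ forming at most $d-1$ boxes with sides $O(k^{1/(d-1)})$. Shift them cyclically in $Q$ by a uniform random vector, and then translate them by an independent uniform vector of $Q$. We obtain a random set $Q'$ of $k$ points. The probability that it contains a given point is $k$ times a number independent of $k$. The probability that a given edge is a boundary edge of $Q'$ is at most $Ck^{\frac{d-2}{d-1}}R^{1-d}$.

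Index the columns of $\Lat$ in direction $e_d$ by $\mathbb Z^{d-1}$, with $0$ a column nearest to the axis. Let $D$ consist of the points with $|x_d-R|\le R/4$ in the columns of $Q'$. Each column starts in $X$ and ends outside $X$, so $\sum_DI_{e_d}=k$. Moreover $\mathbb E\sum_DJ_{e_d}=\lambda k$ with $\lambda$ independent of $k$, and $\mathbb E\Per(D)\le Ck^{\frac{d-2}{d-1}}\log R$ by Lemma~\ref{lem:basic}(3). Apply Lemma~\ref{lem:cut} to $(D,e_d)$ or to $(D-e_d,-e_d)$. For every integer $|k|\le\#Q$ we obtain a modification near $Re_d$ that changes the cardinality by $k$ and raises the energy by at most
\begin{equation}\label{eq:pole}
\lambda k+C|k|^{\frac{d-2}{d-1}}\log R .
\end{equation}
The same holds near $-Re_d$ with some $\lambda'$. The effects of modifications with separated supports add up. Using $\pm\#Q$ at one pole and $\mp\#Q$ at the other, optimality gives $|\lambda-\lambda'|\le CR^{-1}\log R$. So \eqref{eq:pole} holds at both poles.

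Now let $D$ be any subset of a ball of radius $s\le c_0R$, with $c_0$ small. If $D$ meets $X\triangle(X+e)$, apply Lemma~\ref{lem:cut} and restore the cardinality at a pole far from $D$. Using both signs, we find
\[
\Big|\sum_D(J_e-\lambda I_e)\Big|\le C\Per(D)+Cs^{d-2}\log R ,
\]
and this is trivial for the other $D$. Let $\phi$ be $1$-Lipschitz and supported in the ball. Integrating over its level sets and using Lemma~\ref{lem:basic}(3) gives $|\sum\phi(J_e-\lambda I_e)|\le Cs^{d-1}\log R$. A dyadic partition of unity about $x_0$ extends this bound to the components of a field $\Phi$ as in (2).

\noindent{\bf Step 2:} {\it The discrete Rellich identity.}
Let $D_j$ and $D_j^-$ be the forward and backward differences, and let $v^j=v(\cdot+e_j)$. As $v\mu=0$, we have $J_{e_j}(\cdot+e_j)=\Lp(v+v^j)\,D_jv$. The product rule turns this into
\[
J_{e_j}(\cdot+e_j)=\frac12\sum_iD_i^-\big[(D_iv+D_iv^j)(D_jv+D_jv^i)\big]-\frac12D_j\sum_i\big[(D_iv)^2+(D_i^-v)^2\big].
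\]
Multiply by $\Phi^j$ and sum by parts. In $B_{2R}$, the differences of $v$ near $x$ differ from the partial derivatives on the unit cube at $x$ by $O(1/\delta(x))$. Outside $B_{2R}$ the error is $O(R^{d-1}|x|^{-d})$, and $|\nabla v|\le C(R/|x|)^{d-1}$. By Step 1 and Lemma~\ref{lem:basic}(3),
\[
\int\nabla v\cdot M_\Phi\nabla v-\lambda\sum_j\sum_XD_j^-\Phi^j=O(s^{d-1}\log R).
\]
For $\Phi(x)=x$ and $s=R$, the left side is $(d-2)\E(v)-\lambda dN$. Lemma~\ref{lem:rough} gives $|\lambda-1|\le CR^{-1}\log R$. We may therefore replace $\lambda$ by $1$, both here and in \eqref{eq:pole}. This gives the first bound in (2). The second follows in the same way from $\sum\zeta v\Lp v=0$.

Finally, \eqref{eq:pole} gives the upper bound in (1) for $|k|\le cR^{d-1}$. Exchanging $N$ and $N+k$, which multiplies $A^2$ by $1+O(k/N)$, gives the lower bound. Larger $k$ are reached in steps of size $cR^{d-1}$.
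\end{proof}

\subsection{The width bound}
Let $\chi=\one_{\{v>0\}}$ on $\Rd$ and $Z=\nabla v-\chi\nabla V$. By \eqref{eq:close}, $|Z|\le C\min\{1,H\varpi/\dep\}$.

\begin{lemma}\label{lem:tilt}
For $x_0\in\partial B$ and $2H\le s\le R/2$,
\[
\int\omega_{s,x_0}|Z|^2\le Cs^{d-1}\big(\log R+H\sqrt{H/s}\big).
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff for $B_{s/2}(x_0)$ in $B_s(x_0)$. Put $\phi=\zeta V$ and $\Phi=\phi\,\hat x/|\nabla V|$. A direct computation gives $M_\Phi\nabla V=-\nabla\phi$. In $B_s(x_0)$, the functions $\chi$ and $1-\one_{X^\square}$ differ on a set of measure $O(s^{d-1})$. So Proposition~\ref{prop:crude}(2) gives
\[
\int Z\cdot M_\Phi Z-2\int Z\cdot\nabla\phi+\int\chi(\dv\Phi-\nabla V\cdot\nabla\phi)=O(s^{d-1}\log R).
\]
The last integral vanishes if $\chi$ is replaced by $1-\one_B$, and its integrand is $O(H/R)$ where $\dep\le CH$. It is therefore $O(s^{d-1}H^2/R)$. Since $V$ is harmonic, $\int Z\cdot\nabla(\zeta v)=\int\nabla v\cdot\nabla(\zeta v)=O(s^{d-1}\log R)$. Thus we may replace $-\phi$ by $\zeta(v-V)$ in the second integral. Also
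\[
Z\cdot M_\Phi Z=\zeta\big(|Z|^2-2(Z\cdot\hat x)^2\big)+O(\dep|Z|^2/s).
\]
Using $\chi|v-V|\le CH$, we arrive at
\[
\int\zeta\big(3|Z|^2-2(Z\cdot\hat x)^2\big)\le\frac Cs\int_{B_s(x_0)}\big(\dep|Z|^2+H|Z|\big)+Cs^{d-1}\Big(\log R+\frac{H^2}R\Big).
\]
The integral on the right is $O(s^{d-1}H^2\log(s/H))$. This proves the estimate for $\int_{B_{s/2}(x_0)}|Z|^2$. To conclude, sum over the dyadic multiples of $s$ up to $R/2$. Cover the rest of $\partial B$ by boundedly many balls of radius $R/4$, and use the pointwise bound on $Z$ where $\dep\ge cR$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:width}]
{\bf Step 1:} {\it Averages of $h_X$ are small compared with $H$.}
Let $s=R/K\ge CH$, and let $\Phi$ be the field of Lemma~\ref{lem:fields} for the mass $K^{1-d}$ at $\hat x_0$. Since $M_\Phi\hat x=0$ where $\chi=1$, we have $\nabla v\cdot M_\Phi\nabla v=Z\cdot M_\Phi Z$. Moreover
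\[
\int_{X^\square}\dv\Phi=\int(\one_{X^\square}-\one_B)\dv\Phi=s^{d-1}\big(\Pi_Kh_X(\hat x_0)+O(H^2/s)\big).
\]
Proposition~\ref{prop:crude} and Lemma~\ref{lem:tilt} give $|\Pi_Kh_X|\le C(\log R+H\sqrt{H/s})$. Let $T$ be a large constant and choose $K$ with $TH\le R/K<2TH$. Summing over the scales and using Lemma~\ref{lem:rough}, we get
\begin{equation}\label{eq:avg}
\|\Pi_{\le K}h_X\|_\infty\le C\log^2R+CT^{-1/2}H+CH^2/R .
\end{equation}

\noindent{\bf Step 2:} {\it Blow-up at scale $H$.}
Suppose that $H/\log^2R\to\infty$ along a sequence of optimal sets. Pick $x_*\in\partial X$ with $\dep(x_*)=H$. Along a subsequence, $\hat x_*\to\nu$, $H^{-1}v(x_*+H\,\cdot)\to f$ locally uniformly, and $1-\one_{X^\square}(x_*+H\,\cdot)\to\chi_*$ weakly-$*$.

The function $f\ge0$ is Lipschitz and harmonic where it is positive. It satisfies $f(0)=0$, $\sup_{B_t}f\ge ct$ and $|f(y)-(y\cdot\nu)_+|\le C$. Also $\one_{\{f>0\}}\le\chi_*\le1$, and $\chi_*=0$ on $\{y\cdot\nu<-C\}$. Harmonicity gives $\int\nabla f\cdot\nabla(\zeta f)=0$ for all test functions $\zeta$. Comparing with the second bound in Proposition~\ref{prop:crude}(2), we see that the gradients converge strongly in $L^2_{\rm loc}$. The first bound then passes to the limit:
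\begin{equation}\label{eq:stat}
\int\nabla f\cdot M_\Phi\nabla f+\chi_*\dv\Phi=0\qquad\text{for all }\Phi\in C_c^\infty .
\end{equation}
With radial test functions, these two identities give Weiss' formula \cite{W}:
\[
W(t)=\frac1{t^d}\int_{B_t}(|\nabla f|^2+\chi_*)-\frac1{t^{d+1}}\int_{\partial B_t}f^2,\qquad W'(t)=\frac2{t^d}\int_{\partial B_t}\Big(\partial_{\hat y}f-\frac ft\Big)^2 .
\]
Rescalings of $f$ converge strongly in $H^1_{\rm loc}$ along subsequences, for the same reason as above. The blow-down is $(y\cdot\nu)_+$, so $W(\infty)=|B_1|/2$. A blow-up at $0$ is nonzero, homogeneous of degree one, and harmonic where positive. By the Faber--Krahn inequality on $\Sp$, it is positive on at least half of $B_1$. Hence $W(0+)\ge|B_1|/2$. So $W$ is constant, $f$ is homogeneous, and $f=(y\cdot\nu)_+$. Now \eqref{eq:stat} gives $\chi_*=\one_{\{y\cdot\nu>0\}}$.

The rescaled sets therefore converge in $L^1_{\rm loc}$ to a half-space through the origin. The kernel of $\Pi_{\le K}$ has integral $1$ and satisfies \eqref{eq:kernel}. For fixed $T$ it follows that $\Pi_{\le K}h_X(\hat x_*)=|x_*|-R+o(H)$. This has modulus $(1+o(1))H$, which contradicts \eqref{eq:avg} if $T$ is large.
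\end{proof}

\section{Long translations and the Euler--Lagrange equation}\label{sec:long}

From now on $H\lessapprox1$, and the scales are those of \eqref{eq:scales}.

\subsection{Ordering of translates}

\begin{lemma}\label{lem:order}
If $m\in\Zd$ and $|m|\le R^{1/20}$, then $\sum_{m\cdot x\le0}\mu(x)v(x+m)\lessapprox R^{d-1-1/10}$.
\end{lemma}

\begin{proof}
Let $m\ne0$ and $f=(v_{-m}-v)_+$. The functions $\max\{v,v_{-m}\}=v+f$ and $\min\{v,v_{-m}\}$ vanish on $X\cap(X-m)$ and on $X\cup(X-m)$, respectively. Their energies add up to at most $2\E(v)$. The two sets have $N\mp k$ points, with $k\le C|m|R^{d-1}$. By Proposition~\ref{prop:crude}(1), $\E(v+f)$ exceeds $A^2\capa(X\cap(X-m))$ by at most $O^*(|m|^2R^{d-2})$. For finitely supported $\chi$, the function $\chi v$ vanishes on $X$ and is $\E$-orthogonal to $v$. Consequently
\begin{equation}\label{eq:gap}
\Big|\sum f\,\Lp(\chi v)\Big|=|\E(v+f,\chi v)|\lessapprox|m|R^{\frac{d-2}2}\E(\chi v)^{1/2}.
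\end{equation}
Let $s=R^{1/5}$ and $\eta=R^{-1/10}$. Let $\chi\ge0$ be a cutoff at scale $s$, equal to $1$ on $\{|x|\le R+s,\ m\cdot x\le0\}$ and supported within distance $s$ of this set. Then $\E(\chi v)\le CsR^{d-1}$, so the right side of \eqref{eq:gap} is at most $\eta R^{d-1}$.

We have $f\mu=v_{-m}\mu$ and $\Lp(\chi v)=\chi\mu+O(1/s)$. The error occurs only where $\dep\le Cs$, and there only if either $|m\cdot\hat x|\le\eta$, or $m\cdot\hat x\le-\eta$ and $|x|\ge R+s-1$. In the second case \eqref{eq:close} gives $v(x+m)-v(x)\le-\eta/2+O^*(|m|/s)<0$, so $f=0$. The first case concerns $O(sR^{d-1}\eta/|m|)$ points, at which $f\le C|m|$. The error thus contributes $O(\eta R^{d-1})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
Let $(x,x+m)$ be an inversion with $|m|\le2\Lambda_0^3$. Then $|x+m|\le|x|+1$, so $\dep(x)\le CH$. Choose $e$ with $e\cdot\hat x\ge d^{-1/2}$. For some $0\le j\le CH$, the point $x'=x+je$ lies in $\partial X$. With $m'=m-je$ we have $m'\cdot x'\le0$ and $\mu(x')v(x'+m')\ge c$. By Lemma~\ref{lem:order}, there are $O^*(R^{d-1-1/10})$ inversions for each $m$. So the number of bad points is $O^*(\Lambda_0^{6d}R^{d-1-1/10})$, and $\Lambda_0^{6d}=R^{3/100}$.
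\end{proof}

The ordering determines the local correlations of $v$.

\begin{lemma}\label{lem:corr}
Let $\zeta$ be supported in $B_{3R}$, with $|\nabla^j\zeta|\le C(\rho\Lambda_0)^{-j}$ for $0\le j\le2$. For $m,y\in\Zd$ with $|m|\le4r^2$ and $|y|\le r$, the following hold up to errors $O(r^CR^{d-1}/\Lambda_0)$:
\begin{align}
\sum_x\zeta(x)\mu(x)v(x+m)&=\int_{\partial B}\zeta\,(m\cdot\hat x)_+,\label{eq:pair}\\
\sum_x\zeta(x)\big(v(x)v(x+y)-\bar v(x)\bar v(x+y)\big)&=-\frac12\int_{\partial B}\zeta\sum_{m'}\Gamma_2(m')|(m'+y)\cdot\hat x| .\label{eq:two}
\end{align}
\end{lemma}

\begin{proof}
Let $m\ne0$ and $s=\rho\Lambda_0$. Multiply $\zeta$ by a cutoff at scale $s$ that is supported in $\{m\cdot x\ge0,\ \dep\le2s\}$ and equals $1$ on $\{m\cdot x\ge|m|s,\ \dep\le s\}$. By Lemma~\ref{lem:order}, both sides of \eqref{eq:pair} change by $O^*(R^{d-1-1/10})$. The same lemma, applied to $-m$, then allows us to subtract $\sum\zeta v\mu_{-m}$. With $F=v_{-m}-v$, we are left with
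\[
\sum\zeta(F\Lp v-v\Lp F)=-\sum_j\sum(D_j\zeta)(FD_jv-vD_jF).
\]
Let $F_0=m\cdot\nabla V$. By \eqref{eq:close} and the Lipschitz bound, the last bracket equals $\one_{\Rd\setminus B}(F_0\partial_jV-V\partial_jF_0)+O^*(|m|^3/\dep)$. Up to $O^*(|m|^3R^{d-1}/s)$, the sum is therefore
\[
-\int_{\Rd\setminus B}\nabla\zeta\cdot(F_0\nabla V-V\nabla F_0)=\int_{\partial B}\zeta\,m\cdot\hat x .
\]
This proves \eqref{eq:pair}.

On the lattice we have $v-\bar v=-\Gamma_1*\mu$. Write the bracket in \eqref{eq:two} as $(v-\bar v)(x)v(x+y)+\bar v(x)(v-\bar v)(x+y)$ and expand the convolutions. Their tails beyond distance $r^2$ are smaller than any power of $1/R$. Applying \eqref{eq:pair} to each remaining term gives
\[
-\int_{\partial B}\zeta\sum_{m'}\Big(\Gamma_1(m')((m'+y)\cdot\hat x)_++(\kappa*\Gamma_1)(m')((m'-y)\cdot\hat x)_+\Big).
\]
Both kernels are even and have sum zero, and they add up to $\Gamma_2$. This proves \eqref{eq:two}.
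\end{proof}

\subsection{A random competitor}
Let $\Phi$ and $\Lambda$ be as in Proposition~\ref{prop:EL}. Put $\Psi=a\Phi/\Lambda$ and $\ell=\rho\Lambda$, so that $|\nabla^j\Psi|\le Ca\Lambda^{-j}$. We call an error \emph{negligible} if it is $O^*(a^2R^{d-1}/\Lambda)$, and we write $\simeq$ for equality up to such an error.

Take a smooth partition of unity $(\zeta_i)$ of $\Rd$ at scale $\ell$, subordinate to balls $B_\ell(x_i)$ of bounded overlap. If $\Psi=0$ on $B_\ell(x_i)$, let $\pi_{i,n}=\one_{\{n=0\}}$. Otherwise, work in the norm $\|\cdot\|_{\hat x_i}$. Take a regular simplex centred at $\Psi(x_i)$ whose inradius is a large dimensional multiple of $\eps(\hat x_i)$, and move each vertex to a nearest point of $\Zd$. The new simplex still contains $\Psi(B_\ell(x_i))$, because $\Psi$ varies there by at most $Ca\rho\le\eps(\hat x_i)$. Let $\pi_{i,n}(x)$ be the barycentric coordinate of $\Psi(x)$ at the vertex $n$, and $0$ if $n$ is not a vertex.

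The weights $p_n=\sum_i\zeta_i\pi_{i,n}\ge0$, indexed by $n\in\Zd$, satisfy
\[
\sum_np_n=1,\qquad\sum_nn\,p_n=\Psi,\qquad|\nabla^jp_n|\le C\ell^{-j}.
\]
Call $n$ \emph{admissible at} $x$ if $p_n\not\equiv0$ on $B_\ell(x)$. At most $C$ vectors are admissible at any point. Outside the shell $\{||x|-R|\le2\Lambda\}$ only $0$ is admissible. In the shell, admissible vectors satisfy
\begin{equation}\label{eq:adm}
\|n-\Psi(x)\|_{\hat x}\le C\eps(\hat x),\qquad\text{and so}\qquad|n|\le C/\rho,\quad|n\cdot\hat x|\le C .
\end{equation}
Define
\[
Pf=\sum_np_nf_n,\qquad\Sigma=\sum_np_n\,n\otimes n,\qquad\mathcal B(f)=\sum_\Lat Pf\,(P\Lp f-\Lp Pf),\qquad\mathcal V=\sum_\Lat(P\one_X-\one_X).
\]
We have $\mathcal V=\sum_{x\in X}(\sum_np_n(x+n)-1)$. A Taylor expansion gives, with summation over $i$ and $j$,
\begin{equation}\label{eq:vol}
\mathcal V\simeq\int_{X^\square}\dv\Psi+\frac12\int_{\partial B}\hat x_j\,\partial_i\Sigma_{ij},
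\end{equation}
the error being $O^*(\rho^{-C}R^{d-1}/\Lambda^2)$. Since $\int_B\dv\Psi=0$, it follows that $|\mathcal V|\le\rho R^{d-1}$.

\begin{lemma}\label{lem:random}
We have $\mathcal B(v)\ge\mathcal V$ up to a negligible error.
\end{lemma}

\begin{proof}
{\bf Step 1:} {\it The competitor.}
Order the finitely many relevant vectors $n$, and draw one uniform random number in $(0,1)$. Let $n(x)$ be the first vector at which the partial sums of $p_n(x)$ exceed this number. Then $n(x)$ has law $(p_n(x))_n$, and $\mathbb P(n(x)\ne n(y))\le C|x-y|/\ell$. Set
\[
X'=\{x\in\Lat\colon x-n(x)\in X\},\qquad\text{so that}\qquad\mathbb E\,\#X'=N+\mathcal V .
\]
Let $X^+$ be the set of $x$ such that $x-n\in X$ for some $n$ admissible at $x$. Let $S\subset X^+$ be the subset where, in addition, $x-n'\notin X$ for some $n'$ admissible at $x$. These two sets are deterministic. By \eqref{eq:adm},
\[
B_{R-H-C}\cap\Lat\subset X^+\setminus S\subset X'\subset X^+\subset B_{R+H+C}.
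\]
Put $w(x)=v(x-n(x))-Pv(x)$ on $X^+$, and extend $w$ harmonically with limit $0$ at infinity. Then $w=0$ on $X^+\setminus S$, $|w|\lessapprox1$ and $\mathbb Ew=0$. The function $Pv+w$ vanishes on $X'$. Hence
\begin{equation}\label{eq:comp}
A^2\,\mathbb E\capa(X')\le\E(Pv)+\mathbb E\,\E(w),\qquad\E(w)=-\sum_Sw\Lp w .
\end{equation}

\noindent{\bf Step 2:} {\it The set $S$ is sparse.}
Let $\mathsf k(t)=t^{1-d}/(\ell+t)$. We claim that
\begin{equation}\label{eq:sparse}
\#S\lessapprox\rho^{1-1/d}R^{d-1},\qquad\sum_{x\in S}\Big(\frac{\eps(\hat x)}\ell+\sum_{y\in S\setminus\{x\}}\mathsf k(|x-y|)\Big)\lessapprox\frac{\rho^{2-2/d}R^{d-1}}\ell .
\end{equation}
The set $S$ lies in a shell of thickness $O^*(1)$. So each bad point contributes $O^*(1/\ell)$ to the second sum, and by Proposition~\ref{prop:order} we may discard the bad points.

Let $x\in S$ be good and $y\in S\cap B_{2r}(x)$. There are $n$ admissible at $x$ and $n'$ admissible at $y$ with $x-n\in X$ and $y-n'\notin X$. This pair is not an inversion, so \eqref{eq:adm} gives $(y-x)\cdot\hat x\ge-C\eps(\hat x)$. Exchanging the roles of $x$ and $y$, we get
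\begin{equation}\label{eq:slab}
|(y-x)\cdot\hat x|\le C\eps(\hat x).
\end{equation}
Tiling this slab by the cells $\mathcal C_{\hat x}$ shows that $\#(S\cap B_{2r}(x))\le C\eps(\hat x)r^{d-1}$. Thus, after averaging at scale $r$, the counting measure of the good points of $S$ is dominated by $C\eps$ times surface measure on $\partial B$.

Lemma~\ref{lem:dioph} now gives the bound on $\#S$ and on the terms $\eps/\ell$. By \eqref{eq:slab}, the pairs with $|x-y|\le r$ contribute at most $\ell^{-1}\sum_x\mathcal R(\hat x)\le C\ell^{-1}\int_{\partial B}\eps\mathcal R$, where $C_0$ is enlarged in the last step. By Schur's test, the other pairs contribute at most
\[
C\iint_{\partial B\times\partial B}\eps(\hat x)\eps(\hat y)\,\mathsf k(r+|x-y|)\lessapprox\frac1\ell\int_{\partial B}\eps^2 .
\]
By Lemma~\ref{lem:dioph} again, \eqref{eq:sparse} follows. Its second bound is negligible, since $\rho^{1-2/d}\le a^2$ for $d\ge3$.

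\noindent{\bf Step 3:} {\it Two boundary estimates.}
Let $f\ge0$ be subharmonic in $B_s(y)$, $s\le R/2$, and suppose it vanishes there on $B_{R-H-C}$. Then
\begin{equation}\label{eq:ruin}
f(y)\lessapprox s^{-1}\dep(y)\max_{B_{s+1}(y)}f .
\end{equation}
This is trivial unless $s\ge H+\dep(y)$. In that case compare $f/\max f$ with the superharmonic barrier
\[
|\cdot-y|^2/s^2+C_1\big(C_2\tilde V/s-\tilde V^2/s^2\big),\qquad\tilde V=V+CH .
\]
Now apply \eqref{eq:ruin} in both variables to the Green function of $\Lat\setminus X^+$, which is at most $G$. For $y\in B_{2R}$ and $y'\in S$, it follows that the walk started at $y$ first meets $X^+$ at $y'$ with probability
\begin{equation}\label{eq:hit}
O^*\big(\dep(y)(1+|y-y'|)^{-d}\big).
\end{equation}

\noindent{\bf Step 4:} {\it The energy of $w$.}
Fix $x\in S$ and freeze the translation at $x$ by setting $F=v_{n(x)}-\sum_np_n(x)v_n$. This function is harmonic in $B_\ell(x)\setminus X^+$. Since $v_n\mu_n=0$,
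\begin{equation}\label{eq:frozen}
-\mathbb E[w(x)\Lp F(x)]=-\mathbb E\big[(v_{n(x)}-Pv)(\mu_{n(x)}-P\mu)(x)\big]=Pv(x)\,P\mu(x).
\end{equation}
Write $F-w=U_1+U_2$, where $U_1$ equals $(F-w)\one_{B_\ell(x)}$ on $X^+$, is harmonic elsewhere and tends to $0$ at infinity. The function $U_1$ vanishes at $x$ and on $X^+\setminus S$. For $y\in S\cap B_\ell(x)$ we have $|U_1(y)|\lessapprox1$ and $\mathbb E|U_1(y)|\lessapprox|x-y|/\ell$. By \eqref{eq:hit},
\[
\mathbb E|\Lp U_1(x)|\lessapprox\sum_{y\in S\setminus\{x\}}\mathsf k(|x-y|).
\]
The function $U_2$ vanishes on $X^+\cap B_\ell(x)$, so $|U_2|$ is subharmonic in $B_\ell(x)$. By \eqref{eq:ruin} and the mean value inequality,
\[
|\Lp U_2(x)|\lessapprox\ell^{-1-d}\sum_{B_\ell(x)}\big(|F|+|w|+|U_1|\big)\lessapprox\frac{\eps(\hat x)}\ell+\sum_{y\in S}(\ell+|x-y|)^{-d}.
\]
Here we used \eqref{eq:hit} for $w$ and $U_1$. For $F$ we used $|F|\lessapprox\eps(\hat x)+\rho^{-C}/\dep$ on $B_\ell(x)$, which follows from \eqref{eq:close} and \eqref{eq:adm}. The product $Pv\,P\mu$ is supported in $S$. So \eqref{eq:frozen} and \eqref{eq:sparse} give $\mathbb E\,\E(w)\simeq\sum Pv\,P\mu$.

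\noindent{\bf Step 5:} {\it Conclusion.}
Since $Pv-v$ is finitely supported and $v\Lp v=0$, we have $\E(Pv)-\E(v)=-\sum Pv\,\Lp Pv$. By \eqref{eq:comp} and Step 4, $A^2(\mathbb E\capa(X')-m_N)\le\mathcal B(v)$ up to a negligible error.

On the other hand, $k=\#X'-N$ always satisfies $|k|\le|\mathcal V|+\#S\lessapprox\rho^{1-1/d}R^{d-1}$. Proposition~\ref{prop:crude}(1) gives $A^2(\capa(X')-m_N)\ge k-O^*(\rho^{1-2/d}R^{d-2})$. This error is negligible, and $\mathbb Ek=\mathcal V$.
\end{proof}

\subsection{Computation of the variation}

\begin{proof}[Proof of Proposition~\ref{prop:EL}]
{\bf Step 1:} {\it Proof of \eqref{eq:outer}.}
By \eqref{eq:moll} we may replace $\Delta\bar v$ by $\kappa*\mu$. We then freeze $\zeta$ at the points of $\partial X$ and apply \eqref{eq:pair}. Up to errors $O^*(R^{d-1}/r)$, the integral becomes
\[
\sum_m(\kappa*\kappa)(m)\sum_x\zeta(x)\mu(x)v(x+m)=\frac12\int_{\partial B}\zeta\sum_m(\kappa*\kappa)(m)|m\cdot\hat x| .
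\]
From $|y|=\frac2\pi\int_0^\infty(1-\cos ty)t^{-2}\dd t$ we obtain
\[
\frac12\sum_m(\kappa*\kappa)(m)|m\cdot\theta|=\frac1\pi\int_0^\infty\frac{1-\vartheta_r(t\theta)^2}{t^2}\dd t=\beta+O(1/r).
\]
For the last equality, note that a unit segment meets the support of $\vartheta_r$ in length $O(1/r)$. This proves \eqref{eq:outer}.

\noindent{\bf Step 2:} {\it The lattice part of $\mathcal B$.}
We have
\[
\mathcal B(f)=\sum_{n,n',e}\sum_xp_n(x)\big(p_{n'}(x)-p_{n'}(x+e)\big)f(x-n)f(x+e-n').
\]
There are at most $\rho^{-C}$ triples $(n,n',e)$, and each coefficient is $\ell^{-1}$ times a function to which Lemma~\ref{lem:corr} applies. By \eqref{eq:two} and \eqref{eq:Xi},
\[
\mathcal B(v)-\mathcal B(\bar v)\simeq\frac12\int_{\partial B}\sum_{n,n'}p_n\nabla p_{n'}\cdot\sum_m\mathbf b(m)\,|m\cdot\hat x+(n-n')\cdot\hat x| .
\]
By \eqref{eq:adm}, the number $t=(n-n')\cdot\hat x$ satisfies $|t|\le C\eps(\hat x)$. The difference $|y+t|-|y|-t\sgn y$ vanishes for $|y|>|t|$, and it is always at most $2|t|$ in modulus. Since $\mathbf b$ is odd, the inner sum is
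\[
t\sum_m\mathbf b(m)\sgn(m\cdot\hat x)+O(\eps\mathcal R+R^{-1}).
\]
The error is negligible by Lemma~\ref{lem:dioph}. Moreover $\sum_{n,n'}p_n\nabla p_{n'}\,(n-n')\cdot\hat x=-\nabla\Psi^T\hat x$. Hence
\begin{equation}\label{eq:hi}
\mathcal B(v)-\mathcal B(\bar v)\simeq\int_{\partial B}(\Xi_r-2\beta\hat x)\cdot\nabla\Psi^T\hat x .
\end{equation}

\noindent{\bf Step 3:} {\it The smooth part of $\mathcal B$.}
Write $f=\bar v$. The summand of $\mathcal B(f)$ is compactly supported and smooth at scale $r$. By Poisson's formula we may replace the sum by an integral. On its support $\tau\le C\Lambda$, so $|\nabla^jp_n|\le\rho^{-C}\Lambda^{-1}\tau^{1-j}$ for $1\le j\le4$. Any integrand of size $O^*(\rho^{-C}\Lambda^{-1}\tau^{-2})$ on this set has a negligible integral.

Let $P_2=-\Psi\cdot\nabla+\frac12\Sigma_{ij}\partial_i\partial_j$. As $\sum p_n=1$, we may replace $f_n$ by $f_n-f$ in the commutator of $P$ and $\Lp$. Taylor's formula and \eqref{eq:moll} give
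\begin{gather*}
(P\Lp-\Lp P)f=(P_2\Delta-\Delta P_2)f+O(\rho^{-C}\Lambda^{-1}\tau^{-3}),\\
|(P_2\Delta-\Delta P_2)f|\le\frac{Ca}{\Lambda\tau}+\frac{\rho^{-C}}{\Lambda\tau^2},\qquad|Pf-f|\le Ca+\frac{\rho^{-C}}\tau .
\end{gather*}
Since $|f|\le C\tau$, it follows that
\[
\mathcal B(f)\simeq\int f(P_2\Delta-\Delta P_2)f=\int\Big(2\Psi\cdot\nabla f+f\dv\Psi+\partial_i\Sigma_{ij}\,\partial_jf+\frac12f\,\partial_i\partial_j\Sigma_{ij}\Big)\Delta f .
\]
The fourth term is $O^*(\rho^{-C}rR^{d-1}/\Lambda^2)$, hence negligible. The second is given by \eqref{eq:outer}. In the third we may replace $f$ by $\bar V$, by \eqref{eq:moll}. Put $t=|x|$ and $Q(t)=t^{d-1}\partial_t\bar V$. Then $\nabla\bar V\Delta\bar V=\frac12t^{2-2d}(Q^2)'\,\hat x$. Up to errors smaller than any power of $1/R$, the function $Q$ passes from $0$ to $R^{d-1}$ within $|t-R|\le r^2$. Freezing $\partial_i\Sigma_{ij}$ on $\partial B$, we conclude that
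\begin{equation}\label{eq:lo}
\mathcal B(\bar v)\simeq2\int(\Psi\cdot\nabla\bar v)\Delta\bar v+\beta\int_{\partial B}\dv\Psi+\frac12\int_{\partial B}\hat x_j\,\partial_i\Sigma_{ij}.
\end{equation}

\noindent{\bf Step 4:} {\it Conclusion.}
Add \eqref{eq:hi} and \eqref{eq:lo}, and subtract \eqref{eq:vol}. The terms containing $\Sigma$ cancel, and $\dv\Psi-2\hat x\cdot\nabla\Psi^T\hat x=\hat x\cdot M_\Psi\hat x$. So, up to a negligible error, $\mathcal B(v)-\mathcal V$ is $a/\Lambda$ times the left side of \eqref{eq:EL}. By Lemma~\ref{lem:random}, that left side is at least $-O^*(aR^{d-1})$. It is linear in $\Phi$, and the same argument applies to $-\Phi$. This proves \eqref{eq:EL}.
\end{proof}

\end{document}
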